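\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\A{\mathcal{A}}
\def\E{\mathbb{E}}

\begin{document}

\title[Sharp Liouville theorems for anisotropic operators]{Sharp Liouville theorems for anisotropic integro-differential operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Gidas--Spruck Liouville theorem for all symmetric stable operators $L$ of order $2s$, with $n\geq3$ and $s>s_0(n)$. The equation $Lu=u^p$ has no positive solution in $\R^n$ for any $1<p<\frac{n+2s}{n-2s}$, and at the critical exponent its bounded positive solution is unique up to translations and dilations. The spectral measure may be singular, and $s_0$ does not depend on it. The same results hold for every $s\in(0,1)$ when the symbol of $L$ is close to $|\xi|^{2s}$.

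For kernels comparable to that of the fractional Laplacian, we deduce a priori bounds for the Dirichlet problem in the whole subcritical range.
\end{abstract}

\maketitle

\section{Introduction and results}

A symmetric stable L\'evy process is determined by an exponent $s\in(0,1)$ and a finite measure $\mu$ on the unit sphere, its spectral measure. Up to sign, its generator is
\begin{equation}\label{L}
Lu(x)=\int_{S^{n-1}}\int_{\R}\bigl(2u(x)-u(x+r\theta)-u(x-r\theta)\bigr)\frac{dr}{|r|^{1+2s}}\,d\mu(\theta).
\end{equation}
The uniform measure gives a multiple of $(-\Delta)^s$, while an atomic measure gives a sum of one-dimensional operators.

Ros-Oton, Serra, and Valdinoci \cite{RSV} found the Pohozaev identity for these operators. They used it to rule out positive solutions of the critical Dirichlet problem in star-shaped domains. Thus, on that side, the exponent
\[p_*=\frac{n+2s}{n-2s}\]
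plays the same role as for the Laplacian. The other side of the classical theory concerns positive solutions of
\begin{equation}\label{eq}
Lu=u^p\quad\textrm{in }\R^n,\qquad 1<p\leq p_*,
\end{equation}
and this is the subject of the present paper.

For $L=-\Delta$, Gidas and Spruck \cite{GS} proved that there are none if $p<p_*$, and Caffarelli, Gidas, and Spruck \cite{CGS} classified them for $p=p_*$. These theorems are the basis of blow-up analysis and of a priori estimates \cite{GS2,PQS}. For $(-\Delta)^s$ they are due to Chen, Li, and Ou \cite{CLO,CLO2} and to Li \cite{Li}, whose proofs use reflections and the Kelvin transform. The recent proofs of the Lane--Emden conjecture \cite{OA,MW} also deal with rotationally invariant operators.

A general operator \eqref{L} has no reflection symmetry and no Kelvin transform. The Liouville theorems we know of for such operators are those for supersolutions, which stop at the Serrin exponent $\frac{n}{n-2s}$; see Birindelli, Du, and Galise \cite{BDG} and Du and Yang \cite{DY}. Above that exponent, \cite{DY} proves symmetry of decaying solutions for $\sum_i(-\partial_{ii})^s$. Likewise, the a priori bounds of \cite{BDGQ} require the kernel to become isotropic at small scales.

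Here we reach the optimal exponent $p_*$ for every operator \eqref{L} whose order is close enough to two.

\subsection{Assumptions}

Throughout the paper $n\geq2$, and we assume that
\begin{equation}\label{nondeg}
\mu\ \textrm{is not concentrated on a hyperplane.}
\end{equation}
Equivalently, the Fourier symbol $\A(\xi)=c_s\int_{S^{n-1}}|\xi\cdot\theta|^{2s}d\mu(\theta)$ is positive for $\xi\neq0$.

A \emph{solution} of \eqref{eq} is a nonnegative function $u\in L^p_{\rm loc}(\R^n)$ such that $uL\varphi\in L^1(\R^n)$ and $\int uL\varphi=\int u^p\varphi$ for all $\varphi\in C^\infty_c(\R^n)$. We write
\[\beta=\frac{n-2s}{2},\qquad v^{z,\lambda}(x)=\lambda^{-\beta}v\Bigl(\frac{x-z}{\lambda}\Bigr),\]
and we denote by $K$ the fundamental solution of $L$.

\subsection{Main results}

Our main theorem reads as follows.

\begin{thm}\label{main}
For every $n\geq3$ there exists $s_0<1$, depending only on $n$, with the following property. Let $s\in(s_0,1)$, and let $L$ be any operator of the form \eqref{L}-\eqref{nondeg}.
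\begin{itemize}
\item[(a)] If $1<p<p_*$, then every locally bounded solution of \eqref{eq} is identically zero.
\item[(b)] If $p=p_*$, then there is a positive even solution $U$ such that the nontrivial bounded solutions of \eqref{eq} are exactly the functions $U^{z,\lambda}$, with $z\in\R^n$ and $\lambda>0$. Moreover, $U$ is comparable to $K*\chi_{B_1}$, and it minimizes the Sobolev quotient
\begin{equation}\label{sob}
\int_{\R^n}\A(\xi)|\hat v|^2d\xi\Big/\|v\|^2_{L^{p_*+1}(\R^n)}.
\end{equation}
\end{itemize}
\end{thm}

Notice that no regularity, symmetry, or ellipticity constant is imposed on $\mu$, and that no decay or finite energy is imposed on $u$. By (b), the range in (a) is optimal.

Theorem \ref{main} is a consequence of the case $\sigma=1$ of the next result.

\begin{thm}\label{near}
Let $\sigma\in(0,1]$ and $n>2\sigma$. There exists $\varepsilon>0$ such that conclusions {\rm(a)} and {\rm(b)} hold for every operator \eqref{L} satisfying
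\[|s-\sigma|\leq\varepsilon\qquad\textrm{and}\qquad|\A-1|\leq\varepsilon\quad\textrm{on }S^{n-1}.\]
\end{thm}

The condition on $\A$ only asks that $\mu$ be close to a uniform measure in the \emph{weak} sense. For each $s$, it allows atomic measures with enough equidistributed atoms, and rapidly oscillating densities of any size. In general $K$ is then unbounded on the unit sphere, and it is not a small pointwise perturbation of the Riesz kernel.

Our last result passes from $\R^n$ to the Dirichlet problem
\begin{equation}\label{dir}
\left\{\begin{array}{rcll}
Lu&=&f(u)&\textrm{in }\Omega\\
u&=&0&\textrm{in }\R^n\setminus\Omega.
\end{array}\right.
\end{equation}
It involves no smallness condition.

\begin{thm}\label{apriori}
Let $s\in(0,1)$, let $d\mu=a(\theta)d\theta$ with $\Lambda^{-1}\leq a\leq\Lambda$, and let $1<p<p_*$. Assume that \eqref{eq} has no nontrivial bounded solution, as is the case in Theorems \ref{main} and \ref{near}.

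Let $\Omega$ be a bounded $C^{1,1}$ domain, and let $f\geq0$ be locally Lipschitz, with $f(t)/t^p\to1$ as $t\to\infty$. Then all bounded nonnegative weak solutions of \eqref{dir} satisfy $\|u\|_{L^\infty(\Omega)}\leq C$, with $C$ independent of $u$.
\end{thm}

We do not know whether Theorem \ref{main} holds for all $s\in(0,1)$ and all $\mu$. The constants $s_0$ and $\varepsilon$ come from compactness, and they are not explicit.

\subsection{Some ingredients of the proof}

For a \emph{fixed} exponent $p<\frac{n+2}{n-2}$, nonexistence of bounded solutions for $s$ close to one follows at once by compactness. The difficulty is the uniformity as $p\uparrow p_*$, since the limit equation then does have solutions. A solution $u$ looks like a standard bubble near its maximum, but it could contain infinitely many other bubbles, of all larger sizes.

We compare $u$ with a minimizer $U$ of \eqref{sob}, and test the equation for $u-U$ with $Z=\partial_\lambda U^{0,\lambda}|_{\lambda=1}$. This gives
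\begin{equation}\label{key}
\int_{\R^n}ZN\,dx=0,\qquad N=u^p-U^{p_*}-p_*U^{p_*-1}(u-U)\geq0.
\end{equation}
This identity replaces the local Pohozaev identity in the blow-up analysis of Schoen \cite{Sch} and Li \cite{Li95}; see \cite{JLX} for the fractional Laplacian. From those works we take the idea that subcriticality and the presence of other bubbles contribute with the same sign.

In the isotropic case $Z$ is positive outside a ball. This cannot be expected here. For $L=\sum_i(-\partial_{ii})^s$ and $n>2+6s$, the function $U$ decays like $|x|^{-1-2s}$ along the axes, which is slower than $|x|^{-\beta}$. The main point of the paper, Proposition \ref{sign}, is that $Z$ nevertheless has the right sign on average against everything that $N$ can contain. To prove it we use that stable densities are mixtures of Gaussians, and that the bubble at the maximum of $u$ is the smallest one.

Since the Harnack inequality may fail for $L$, the reduction to bounded solutions also needs an argument. Finally, in Theorem \ref{apriori} no Liouville theorem in a half-space is available. We use instead the identity of \cite{RSV}, in the spirit of de Figueiredo, Lions, and Nussbaum \cite{FLN}.

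\vspace{2mm}

Section \ref{sec2} contains the estimates for the kernels, and Section \ref{sec3} the sign properties of $Z$. In Section \ref{sec4} we reduce the problem to bounded solutions. The minimizer $U$ and its linearized equation are studied in Section \ref{sec5}. Theorems \ref{main} and \ref{near} are proved in Section \ref{sec6}, and Theorem \ref{apriori} in Section \ref{sec7}.

\section{Heat kernels and potentials}\label{sec2}

Let $h_t$ be the heat kernel of $L$, with Fourier transform $e^{-t\A}$. Let $\gamma_\tau$ be the Gaussian density with covariance $\tau\,{\rm Id}$, and set
\[G=\int_0^\infty e^{-t}h_t\,dt,\qquad K=\int_0^\infty h_t\,dt=\sum_{m\geq1}G^{*m},\qquad W=K*\gamma_1.\]
We have $h_t(x)=t^{-n/2s}h_1(t^{-1/2s}x)$ and $\int_{|y|>R}h_t\leq CtR^{-2s}$. Also,
\begin{equation}\label{basic}
h_t*K\leq K,\qquad K*\gamma_\tau(x)=\tau^{-\beta}W(x/\sqrt\tau).
\end{equation}
Separating small and large jumps, $h_1$ is the convolution of a Schwartz function with a probability measure. Hence,
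\begin{equation}\label{amalgam}
\sum_{z\in\mathbb Z^n}\ \sup_{z+[0,1]^n}h_1<\infty.
\end{equation}
The same holds with $|L\varphi|$ in place of $h_1$, for $\varphi\in C_c^\infty$.

The first lemma is classical. It is a form of the LePage representation \cite{ST}; see also \cite{Ka,Wo} for the resulting unimodality.

\begin{lem}\label{mix}
The functions $h_t$ and $W$ are mixtures of centered Gaussians. In particular, $r\mapsto h_t(\sqrt r\,x)$ and $r\mapsto W(\sqrt r\,x)$ are nonincreasing and log-convex.
\end{lem}

\begin{proof}
For some $c>0$,
\[\A(\xi)=c\int_{S^{n-1}}\int_0^\infty\bigl(1-e^{-\tau(\xi\cdot\theta)^2/2}\bigr)\frac{d\tau}{\tau^{1+s}}\,d\mu(\theta).\]
Let $(\tau_i,\theta_i)$ be a Poisson point process with intensity $ct\,\tau^{-1-s}d\tau\,d\mu$, and let $\Sigma=\sum_i\tau_i\,\theta_i\otimes\theta_i$. Then $\E\,e^{-\xi\cdot\Sigma\xi/2}=e^{-t\A(\xi)}$. This is integrable in $\xi$, so $\Sigma$ is almost surely invertible, and $h_t$ is the average of the Gaussians with covariance $\Sigma$. The statement for $W$ follows.
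\end{proof}

We will use the standard bubble and its critical power,
\[\Phi(x)=(1+|x|^2)^{-\beta},\qquad F=\Phi^{p_*}=(1+|x|^2)^{-\frac{n+2s}2}.\]
They satisfy $\kappa_s(-\Delta)^s\Phi=F$ for a constant $\kappa_s>0$, continuous in $s$.

Theorem \ref{near} will be proved by contradiction, and we may multiply $L$ by a constant. Thus, \emph{in the rest of this section and in Sections \ref{sec3}, \ref{sec5}, and \ref{sec6}}, $L=L_j$ is a sequence of operators with
\begin{equation}\label{seq}
s_j\to\sigma,\qquad\A_j\to\kappa_\sigma\quad\textrm{uniformly on }S^{n-1}.
\end{equation}
We omit the index $j$, and we mark with $\infty$ the objects associated with $L_\infty=\kappa_\sigma(-\Delta)^\sigma$. All statements are meant for $j$ large, constants do not depend on $j$, and $o(1)$ refers to $j\to\infty$.

By Fourier inversion, $h_t\to h_{t,\infty}$ uniformly with all derivatives, and hence in $L^1$. Moreover, $h_t\leq Ct^{-n/2s}$. It follows that $G\to G_\infty$ in $L^1$, that $K\to K_\infty$ in $L^1_{\rm loc}$, and that $W\to W_\infty$ uniformly. The function $W_\infty$ is comparable to $\Phi_\infty$.

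The log-convexity in Lemma \ref{mix}, used at $r=0$, gives
\[h_1(x)\geq h_1(0)\exp\Bigl(\frac{x\cdot D^2h_1(0)x}{2h_1(0)}\Bigr)\geq ce^{-C|x|^2}.\]
Hence there are $\eta_0,\tau_0\in(0,1/2)$ such that
\begin{equation}\label{doeblin}
G\geq\eta_0\gamma_{\tau_0}.
\end{equation}

We measure right hand sides in the two norms
\[[g]=\sup_{\R^n}\frac{K*|g|}{W},\qquad\|g\|=\int_{\R^n}W|g|.\]
Since $K$ is even,
\begin{equation}\label{dual}
\int_{\R^n}|g_1|\,(K*|g_2|)\leq[g_1]\,\|g_2\|.
\end{equation}

\begin{lem}\label{weights}
The following hold.
\begin{itemize}
\item[(i)] For $R\geq1$, we have $[\chi_{B_R}]\leq CR^n$ and $[F\chi_{B_R^c}]\leq CR^{-2s}$.
\item[(ii)] If $0\leq\varrho\leq CF$ and $\int_{B_1}\varrho\geq c$, then $K*\varrho$ is comparable to $W$. In particular, $W(z+\lambda x)\leq CW(x)$ for $|z|\leq1$ and $\frac12\leq\lambda\leq2$.
\item[(iii)] We have $[W^{p_*}]\leq C$, and $\displaystyle\lim_{R\to\infty}\limsup_{j\to\infty}\,[W^{p_*}\chi_{B_R^c}]=0$.
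\end{itemize}
\end{lem}

\begin{proof}
Let $\varrho\geq0$ with $\int_{B_1}\varrho\geq c$. Since $h_{R^{2s}}\geq cR^{-n}$ in $B_{2R}$, we have $\chi_{B_R}\leq CR^nh_{R^{2s}}*\varrho$. By \eqref{basic}, $K*\chi_{B_R}\leq CR^nK*\varrho$. Summing over dyadic annuli,
\[K*(F\chi_{B_R^c})\leq CR^{-2s}K*\varrho,\qquad K*F\leq CK*\varrho.\]
This gives (i) and (ii). For the last assertion in (ii), use \eqref{basic} and take for $\varrho$ a translate of $\gamma_{\lambda^{-2}}$.

To prove (iii), write $W=\int_0^\infty w_t\,dt$, with $w_t=h_t*\gamma_1\leq C(1+t)^{-n/2s}$. By H\"older's inequality,
\[W^{p_*}\leq C\int_0^\infty(1+t)^{p_*-\frac12}\,w_t^{p_*}\,dt.\]
Since $K*w_t\leq W$, we get
\[[W^{p_*}\chi_{B_R^c}]\leq C\int_0^\infty(1+t)^{p_*-\frac12}\sup_{B_R^c}w_t^{p_*-1}\,dt.\]
As $\frac{n}{2s}(p_*-1)=p_*+1$, the integrand is at most $C(1+t)^{-3/2}$. For each $t$, the functions $w_t$ converge uniformly to a function that vanishes at infinity, and (iii) follows.
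\end{proof}

We next show that $W$ decreases along every ray at a definite rate.

\begin{lem}\label{margin}
We have $-x\cdot\nabla W(x)\geq cW(x)$ for all $|x|\geq1$.
\end{lem}

\begin{proof}
By log-convexity, it suffices to find $M>2$ such that $W(Mx)\leq\frac12W(x)$ for all $|x|\geq1$.

Let $m$ be a large integer, and take $M$ so large that $W\leq1/m$ outside $B_{M/2m}$. Let $y=Mx$, and
\[y_i=y-\frac{iM}{m}\frac{y}{|y|},\qquad g=\sum_{i=1}^m\psi(\cdot-y_i),\]
where $\psi\in C_c^\infty(B_1)$ is a fixed nonnegative function with integral one. Then $K*g\leq C\sum_iW(\cdot-y_i)\leq C$, with $C$ independent of $m$.

The points $y_i$ lie on the segment from $0$ to $y$. By Lemmas \ref{mix} and \ref{weights}(ii), $W\geq cW(y)$ on the support of $g$. Thus, for a smaller $c$, the smooth function $w=W-cW(y)K*g$ is nonnegative there. Elsewhere $Lw=\gamma_1>0$, and $w$ vanishes at infinity. By the maximum principle, $w\geq0$ in $\R^n$.

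We now convolve $w$ with $\gamma_{M^2-1}$ and evaluate at $y$. By \eqref{basic}, $K*\gamma_{M^2-1}\geq cM^{-2\beta}$ in $B_{M+1}$, and so
\[M^{-2\beta}W(x)=K*\gamma_{M^2}(y)\geq c\,m\,M^{-2\beta}W(y).\]
It only remains to choose $m\geq2/c$.
\end{proof}

The last lemma extracts from $K$ a Gaussian factor as wide as we wish.

\begin{lem}\label{split}
For every $\tau>0$ there are nonnegative measures $k$ and $K'$ such that
\[K=k+\gamma_\tau*K',\qquad[k*F]\leq C_\tau.\]
\end{lem}

\begin{proof}
By \eqref{doeblin}, $G-\eta_0\gamma_{\tau_0}$ is nonnegative, with mass $1-\eta_0$. Let
\[H=\sum_{m\geq0}(G-\eta_0\gamma_{\tau_0})^{*m},\qquad Q=\eta_0\gamma_{\tau_0}*H,\qquad\bar K=\delta_0+K.\]
Expanding $\bar K=\sum_{m\geq0}G^{*m}$ according to the first factor $\eta_0\gamma_{\tau_0}$, we find $\bar K=H+Q*\bar K$. In particular, $Q*K\leq K$. Iterating,
\[K=k+Q^{*m}*\bar K,\qquad k=\sum_{i<m}Q^{*i}*H-\delta_0\geq0.\]
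If $m\tau_0>\tau$, then $Q^{*m}$ contains the factor $\gamma_\tau$. Finally, $K*F\leq CK*\gamma_{2\tau_0}$ by Lemma \ref{weights}(ii), so that
\[K*k*F\leq C\sum_{i<m}Q^{*(i+1)}*K*\gamma_{\tau_0}\leq Cm\,W.\qedhere\]
\end{proof}

\section{Interaction between two bubbles}\label{sec3}

Let
\[F_\lambda=(\Phi^{0,\lambda})^{p_*}=\Bigl(\frac{\lambda}{\lambda^2+|x|^2}\Bigr)^{\beta+2s},\qquad\zeta=\partial_\lambda F_\lambda\big|_{\lambda=1}=(\beta+2s)\frac{|x|^2-1}{|x|^2+1}\,F,\]
and $Z_0=K*\zeta$. Then $|Z_0|\leq CW$. We will see in Section \ref{sec5} that $Z_0$ is a good approximation of the function $Z$ in \eqref{key}.

\begin{prop}\label{sign}
There is $c_0>0$ such that:
\begin{itemize}
\item[(i)] $Z_0\geq c_0W-\ell$ in $\R^n$, for some function $\ell\geq0$ with $[\ell]\leq C$.
\item[(ii)] For all $\lambda\geq1$ and $|z|\geq2$,
\[\int_{\R^n}Z_0(x)F_\lambda(x-z)\,dx\geq c_0\int_{\R^n}W(x)F_\lambda(x-z)\,dx.\]
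\end{itemize}
\end{prop}

\begin{proof}
Since $\int F_\lambda=\lambda^\beta\int F$, the radial function $\psi=\zeta-\frac\beta2F$ has positive integral. It is negative in a ball $B_{r_1}$ and positive outside.

(i) Let $\omega(r)$ be the mean of $y\mapsto e^{x\cdot y/\tau}$ over $\partial B_r$, which is nondecreasing in $r$. Then
\[\psi*\gamma_\tau(x)=\gamma_\tau(x)\int\psi(y)e^{-\frac{|y|^2}{2\tau}}\omega(|y|)\,dy\geq\gamma_\tau(x)\,\omega(r_1)\int\psi(y)e^{-\frac{|y|^2}{2\tau}}dy.\]
We fix $\tau$ so large that the last integral is positive. By Lemma \ref{split}, $K*\psi\geq k*\psi\geq-Ck*F$. Since $Z_0=\frac\beta2K*F+K*\psi$, we obtain (i).

(ii) We have to show that $Z_0*F_\lambda(z)\geq c_0W*F_\lambda(z)$. Take $R>r_1$ such that $\int_{B_R}\psi\geq c$. As $|\nabla\log F_\lambda|\leq C/\lambda$, there is $\lambda_0$ such that $\psi*F_\lambda\geq0$ for all $\lambda\geq\lambda_0$. This proves (ii) for such $\lambda$.

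Assume now that $1\leq\lambda\leq\lambda_0$. We have
\[F_\lambda=c\,\lambda^\beta\int_0^\infty\gamma_\tau\,\rho_\lambda(\tau)\,d\tau,\qquad\rho_\lambda(\tau)=c'\lambda^{2s}\tau^{-1-s}e^{-\frac{\lambda^2}{2\tau}},\]
where $\rho_\lambda$ is a probability density. Let $X$ and $Y$ be independent random variables with densities $\rho_1$ and $\rho_\lambda$. Then $t^2X$ has density $\rho_t$, and by \eqref{basic}
\[K*F_t*F_\lambda(z)=c^2\,\E\left[\Bigl(\frac{t\lambda}{t^2X+Y}\Bigr)^\beta W\Bigl(\frac{z}{\sqrt{t^2X+Y}}\Bigr)\right].\]
We differentiate at $t=1$, which is allowed because $X$ has all negative moments. Writing $b=z/\sqrt{X+Y}$, we get
\[Z_0*F_\lambda(z)=c^2\,\E\left[\frac{\lambda^\beta}{(X+Y)^{\beta+1}}\Bigl\{\beta\,(Y-X)\,W(b)-X\,b\cdot\nabla W(b)\Bigr\}\right].\]
Since $\lambda\geq1$, the quotient $\rho_\lambda/\rho_1$ is nondecreasing. That is,
\[\rho_1(x)\rho_\lambda(y)\geq\rho_1(y)\rho_\lambda(x)\qquad\textrm{for }x<y.\]
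Exchanging $X$ and $Y$, we deduce that the term with $Y-X$ has nonnegative expectation.

The second term is pointwise nonnegative. On the event $X,Y\in[1,2]$ we have $|b|\geq1$, and so $-b\cdot\nabla W(b)\geq cW(b)\geq cW(z)$ by Lemma \ref{margin}. This event has probability at least $c$, and therefore $Z_0*F_\lambda(z)\geq cW(z)$. To finish, note that $\gamma_1*F_\lambda\leq CF$, and thus $W*F_\lambda\leq CW$.
\end{proof}

\section{Reduction to bounded solutions}\label{sec4}

In this section $L$ is a \emph{fixed} operator \eqref{L}-\eqref{nondeg}, $p>1$, and $\alpha=1/(p-1)$. Constants may depend on $L$ and $p$. Recall that \eqref{eq} is invariant under the rescaling $u\mapsto R^{2s\alpha}u(x_0+R\,\cdot)$.

\begin{lem}\label{rep}
Any solution of \eqref{eq} satisfies
\begin{equation}\label{morrey}
\int_{B_R(x)}u^p\leq CR^{n-2s\alpha p},\qquad h_t*u\leq(\alpha/t)^\alpha,
\end{equation}
for all $x$, $R$, and $t$. Moreover, almost everywhere,
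\begin{equation}\label{formulas}
u=h_t*u+\int_0^th_\tau*u^p\,d\tau=G*(u+u^p)=K*u^p.
\end{equation}
\end{lem}

\begin{proof}
Let $\psi\in C_c^\infty$ with $0\leq\psi\leq1$, and let $\varphi=\psi^m$ with $m$ large. By convexity, $L\varphi\leq m\psi^{m-1}L\psi\leq C\varphi^{1/p}$. Hence $\int u^p\varphi\leq C\int u\varphi^{1/p}$, and the first bound follows from H\"older's inequality and scaling.

Thus, for any mollifier $\varrho$, the function $u*\varrho$ is bounded together with its derivatives, and $L(u*\varrho)=u^p*\varrho$. The function $y(t)=h_t*u*\varrho(x)$ then satisfies
\[y'=-h_t*u^p*\varrho(x)\leq-y^p,\]
by Jensen's inequality. This gives the second bound and the first formula in \eqref{formulas}. The other two follow by integrating against $e^{-t}dt$ and by letting $t\to\infty$.
\end{proof}

The same proof works for the Laplacian. By \eqref{formulas}, bounded solutions are uniformly continuous.

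We fix an exponent $r$ with $p<r<2p-1$ and $r\leq p+1$. For a small $\varepsilon_0>0$, we define
\[T(x)=\inf\bigl\{t>0:\ t^\alpha\,h_t*u(x)>\varepsilon_0\bigr\}\in[0,\infty].\]

\begin{lem}\label{epsreg}
If $\varepsilon_0$ is small enough, the following hold for any solution $u$.
\begin{itemize}
\item[(i)] If $u$ is locally bounded and $T\geq1$ in $B_2$, then $\|u\|_{L^r(B_1)}\leq C$.
\item[(ii)] If $T\geq1$ in $\R^n$ and $\sup_x\|u\|_{L^r(B_1(x))}<\infty$, then $u\leq1$.
\end{itemize}
\end{lem}

\begin{proof}
We use Hedberg's argument \cite{He}. For $0\leq g\leq u^p$, let
\[g^*=\sup_{0<t\leq1}\frac1t\int_0^th_\tau*g\,d\tau.\]
At a point where $T\geq1$ we have $\int_0^1h_\tau*g\,d\tau\leq tg^*+\varepsilon_0t^{-\alpha}$ for every $t>0$, because $\int_t^\infty h_\tau*u^p\,d\tau=h_t*u$. Optimizing in $t$,
\begin{equation}\label{hedberg}
\int_0^1h_\tau*g\,d\tau\leq2\varepsilon_0^{1-1/p}(g^*)^{1/p}.
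\end{equation}
By the Hopf--Dunford--Schwartz maximal theorem \cite[Section VIII.7]{DS}, the map $g\mapsto g^*$ is bounded in $L^{r/p}(\R^n)$. It is also bounded in $L^{r/p}(\omega\,dx)$, with $\omega=G*\gamma_1$. Indeed, $h_t*\omega\leq e^t\omega$, so convolution with $e^{-t}h_t$ is a contraction both in $L^1(\omega\,dx)$ and in $L^\infty$.

(i) Let $1\leq\rho<\rho'\leq2$. In $B_\rho$ we have
\[u\leq\varepsilon_0+\int_0^1h_\tau*(u^p\chi_{B_{\rho'}})\,d\tau+\sum_{k\geq0}w_k,\qquad w_k=\int_{2^{-k-1}}^{2^{-k}}h_\tau*(u^p\chi_{B_{\rho'}^c})\,d\tau.\]
By \eqref{morrey} and the tail bound for $h_\tau$,
\[w_k\leq h_{2^{-k-1}}*u\leq C2^{k\alpha},\qquad\|w_k\|_{L^1(B_\rho)}\leq C4^{-k}(\rho'-\rho)^{-2s}.\]
Since $\alpha(r-1)<2$, the norms $\|w_k\|_{L^r(B_\rho)}$ are summable. Using \eqref{hedberg}, we get
\[\|u\|_{L^r(B_\rho)}\leq\tfrac12\|u\|_{L^r(B_{\rho'})}+C(\rho'-\rho)^{-2s/r}.\]
The standard iteration over the radii gives (i).

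(ii) We apply \eqref{hedberg} to $u^p\chi_{\{u\leq2\}}$ and to $g=u^p\chi_{\{u>2\}}$. This yields $(u-1)_+\leq2\varepsilon_0^{1-1/p}(g^*)^{1/p}$. Since $g^{1/p}\leq2(u-1)_+$, we find
\[\|(u-1)_+\|_{L^r(\omega\,dx)}\leq\tfrac12\|(u-1)_+\|_{L^r(\omega\,dx)}<\infty.\qedhere\]
\end{proof}

\begin{prop}\label{bounded}
If \eqref{eq} has a nontrivial locally bounded solution, then it has a nontrivial bounded solution.
\end{prop}

\begin{proof}
If $\inf T>0$, then $u$ is bounded, by Lemma \ref{epsreg} and scaling. Assume that $\inf T=0$.

By \eqref{amalgam}, and by \eqref{morrey} with $R=t^{1/2s}$, we have $t^\alpha\int_{|y|>1}h_t(y)u(x-y)\,dy\to0$ as $t\to0$, uniformly in $x$. Hence $T$ is bounded below by a positive constant on each compact set.

We now use the doubling argument of \cite{PQS}. Start at a point $x$ with $T(x)<\infty$. Whenever the ball of center $x$ and radius $jT(x)^{1/2s}$ contains a point where $T<T(x)/2$, move to that point. All these points stay in a compact set, so the process stops. After rescaling at the last point, we obtain solutions $u_j$ with
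\[2^\alpha h_2*u_j(0)=\varepsilon_0,\qquad T_j\geq1\ \textrm{ in }B_j.\]

By \eqref{morrey} and the formula $u_j=G*(u_j+u_j^p)$, the sequence is precompact in $L^1_{\rm loc}$. By Lemma \ref{epsreg}(i), a subsequence converges in $L^p_{\rm loc}$ to a function $v$ with $\sup_x\|v\|_{L^r(B_1(x))}\leq C$. Thanks to \eqref{amalgam} and \eqref{morrey}, $v$ is a solution and $h_t*u_j\to h_t*v$ pointwise. Thus $v\not\equiv0$, and $v\leq1$ by Lemma \ref{epsreg}(ii).
\end{proof}

\section{The minimizer and the linearized equation}\label{sec5}

We return to a sequence of operators satisfying \eqref{seq}. We will use the following result, contained in Theorems 1.1 and 1.4 of \cite{Li}; see also \cite{CLO,CLO2}.

\begin{thm}[\cite{CLO,CLO2,Li}]\label{iso}
Let $v$ be a positive and locally bounded solution of $v=K_\infty*v^p$, with $1<p\leq p_{*,\infty}$. Then $p=p_{*,\infty}$, and $v=\Phi_\infty^{z,\lambda}$ for some $z\in\R^n$ and $\lambda>0$.
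\end{thm}

\begin{lem}\label{compact}
Let $u=u_j$ solve \eqref{eq} with exponent $p=p_j\in(1,p_*]$. Assume that $u\leq1$ and $u(0)\geq\eta>0$. Then $p_*-p\to0$, and a subsequence converges locally uniformly to $\Phi_\infty^{z,\lambda}$, with $1\leq\lambda\leq C_\eta$ and $|z|\leq C_\eta$.
\end{lem}

\begin{proof}
For each $j$ we have $h_t*u(0)\geq c_jt^{-n/2s}$ for $t\geq1$. By \eqref{morrey}, this forces $p\geq1+2s/n$.

Since $u=G*(u+u^p)$ and $G\to G_\infty$ in $L^1$, the sequence is equicontinuous. Any limit $v$ is a positive solution for $L_\infty$, with $v\leq1$ and $v(0)\geq\eta$. We conclude by Lemma \ref{rep} and Theorem \ref{iso}.
\end{proof}

\begin{lem}\label{minimizer}
There is a positive minimizer $U$ of \eqref{sob} that solves $LU=U^{p_*}$ and satisfies
\begin{equation}\label{U}
U\to\Phi_\infty\ \textrm{locally uniformly},\qquad cW\leq U\leq CW,\qquad|\nabla U|\leq C.
\end{equation}
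\end{lem}

\begin{proof}
\emph{Step 1.} The numerator in \eqref{sob} is the square of an equivalent Hilbert norm in $\dot H^s$, and the quotient is invariant under translations and dilations. By the refined Sobolev inequality (see \cite{PP}), a normalized minimizing sequence has a nonzero weak limit after applying these symmetries. By the Brezis--Lieb lemma \cite{BL}, the limit is a minimizer.

Taking its absolute value and multiplying by a constant, we get a solution $U\in L^{p_*+1}$. Using $\Phi$ as a competitor, we find
\begin{equation}\label{energy}
\int U^{p_*+1}\leq\int\Phi_\infty^{p_*+1}+o(1).
\end{equation}
Since $U\in L^{p_*+1}$, we have $t^{1/(p_*-1)}\|h_t*U\|_{L^\infty}\to0$ as $t\to0$. By Lemma \ref{epsreg}(ii) and scaling, $U$ is bounded. It is then uniformly continuous and tends to zero at infinity, and we normalize it by $U(0)=\max U=1$. By Lemma \ref{compact}, $U\to\Phi_\infty$ locally uniformly. Also, $U=K*U^{p_*}\geq cW$.

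\emph{Step 2.} We use the first formula in \eqref{formulas}, with $t=1/(2p_*)$. By Cauchy--Schwarz on the Fourier side, $|\nabla h_t*U|\leq C\|U\|_{\dot H^s}\leq C$. Hence,
\[\|U(\cdot+y)-U\|_{L^\infty}\leq C|y|+\tfrac12\|U(\cdot+y)-U\|_{L^\infty},\]
and so $|\nabla U|\leq C$.

\emph{Step 3.} For any fixed $R$, we have $K*(U^{p_*}\chi_{B_R})\leq2K*F\leq C_1W$, with $C_1$ independent of $R$. Let $v_0=0$, and
\[v_{k+1}=K*(U^{p_*}\chi_{B_R})+K*(v_k^{p_*}\chi_{B_R^c}).\]
If $R$ is large, then $v_k\leq2C_1W$ for all $k$, by induction and Lemma \ref{weights}(iii). Thus $v_k$ increases to a function $v\leq\min\{U,2C_1W\}$, and
\[0\leq U-v\leq K*\bigl(p_*U^{p_*-1}\chi_{B_R^c}(U-v)\bigr).\]
By the dual form of the Sobolev inequality,
\[\|U-v\|_{L^{p_*+1}}\leq C\|U\|_{L^{p_*+1}(B_R^c)}^{p_*-1}\|U-v\|_{L^{p_*+1}}.\]
By \eqref{energy} and the local convergence of $U$, the factor on the right is less than one for $R$ large. Hence $U=v\leq2C_1W$.
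\end{proof}

In the next two lemmas, $U$ is any sequence of solutions of $LU=U^{p_*}$ satisfying \eqref{U}, and $V=p_*U^{p_*-1}$. We write $\dot\Phi_\infty=\partial_\lambda\Phi_\infty^{0,\lambda}|_{\lambda=1}$.

\begin{lem}\label{jacobi}
The function $Z=-x\cdot\nabla U-\beta U$ satisfies
\[Z=K*(VZ),\qquad|Z-Z_0|\leq o(1)\,W.\]
Moreover, $Z_0\to\dot\Phi_\infty$ locally uniformly.
\end{lem}

\begin{proof}
For $\lambda$ close to one, let $D=(U^{0,\lambda}-U)/(\lambda-1)$. Then $D=K*(V_\lambda D)$, with $0\leq V_\lambda\leq CW^{p_*-1}$. The number $m=\sup|D|/W$ is finite, and $|D|\leq CR$ in $B_R$ for $R\geq1$. Hence,
\[m\leq C_R+Cm\,[W^{p_*}\chi_{B_R^c}].\]
Taking $R$ large, we get $m\leq C$. Letting $\lambda\to1$, we find that $|Z|\leq CW$ and $Z=K*(VZ)$ almost everywhere.

Therefore $Z=G*(Z+VZ)$, and these functions have equicontinuous representatives. They converge to $\dot\Phi_\infty$ as distributions, and thus locally uniformly. It follows that $VZ-\zeta\to0$ locally uniformly. Since $|VZ-\zeta|\leq C(W^{p_*}+F)$, Lemma \ref{weights} gives $[VZ-\zeta]\to0$.
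\end{proof}

Fix $\psi_0,\dots,\psi_n\in C_c^\infty(\R^n)$ that are biorthogonal to $\dot\Phi_\infty,\partial_1\Phi_\infty,\dots,\partial_n\Phi_\infty$.

\begin{lem}\label{linear}
Let $\phi=K*g$, with $\|g\|<\infty$ and $\int\phi\,\psi_i=0$ for all $i$. Then,
\[\|g\|\leq C\|g-V\phi\|.\]
\end{lem}

\begin{proof}
Otherwise, along a subsequence, $\|g\|=1$ and $\|g-V\phi\|\to0$. By \eqref{dual},
\[\|g\chi_{B_R^c}\|\leq C[W^{p_*}\chi_{B_R^c}]+o(1),\]
which is small for $R$ large. By \eqref{dual} again, $K*(g\chi_{B_R^c})$ is then small in $L^1_{\rm loc}$. On the other hand, $K*(g\chi_{B_R})$ is precompact in $L^1_{\rm loc}$, because $K$ converges in $L^1_{\rm loc}$.

Thus, up to a further subsequence, $\phi\to\phi_\infty$ and $g\to V_\infty\phi_\infty$ in $L^1_{\rm loc}$, where $V_\infty=p_{*,\infty}\Phi_\infty^{p_{*,\infty}-1}$. Moreover,
\[\phi_\infty=K_\infty*(V_\infty\phi_\infty),\qquad\int W_\infty V_\infty|\phi_\infty|=1.\]

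We now use the nondegeneracy of the bubble \cite{DPS}, which holds in this class. Indeed, by stereographic projection, $\phi_\infty/\Phi_\infty$ is an $L^1(S^n)$ eigenfunction of the Riesz operator on the sphere, with eigenvalue $1/p_{*,\infty}$. On spherical harmonics of degree $l$, this operator acts as multiplication by $\prod_{i<l}\frac{n-2\sigma+2i}{n+2\sigma+2i}$. Hence only $l=1$ can occur, and $\phi_\infty$ is a linear combination of $\dot\Phi_\infty,\partial_1\Phi_\infty,\dots,\partial_n\Phi_\infty$. The orthogonality conditions give $\phi_\infty=0$, a contradiction.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{near}}\label{sec6}

Both theorems will follow from the next proposition.

\begin{prop}\label{isolation}
Assume \eqref{seq}, and let $U$ be given by Lemma \ref{minimizer}. Let $u=u_j$ be nontrivial bounded solutions of \eqref{eq}, with exponents $p=p_j\in(1,p_*]$. Then, for $j$ large, $p=p_*$ and $u=U^{z,\lambda}$ for some $z$ and $\lambda$.
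\end{prop}

\begin{proof}
\emph{Step 1: the identity.} After rescaling and translating, $\sup u=1$ and $u(0)\to1$. By Lemma \ref{compact}, $u\to\Phi_\infty$ locally uniformly, and $\epsilon:=p_*-p\to0$.

The maps $(z,\lambda)\mapsto\bigl(\int(u-U^{z,\lambda})\psi_i\bigr)_{0\leq i\leq n}$ converge uniformly, near $(0,1)$, to a map with a nondegenerate zero at that point. By degree theory, they vanish at some $(z_j,\lambda_j)\to(0,1)$. We replace $U$ by $U^{z_j,\lambda_j}$, which still satisfies \eqref{U}. Let
\[\phi=u-U,\qquad g=u^p-U^{p_*},\qquad N=g-V\phi.\]
Then $\phi=K*g$. Also $\|g\|<\infty$, since $\int Wu^p=\int\gamma_1u$. We have $N=N_1+N_2$, where
\[N_1=u^{p_*}-U^{p_*}-V\phi\geq0,\qquad N_2=u^p-u^{p_*}\geq0.\]
Set $\delta=\int WN$. By Lemma \ref{linear}, and since $N_2\geq c\epsilon$ in $B_2\setminus B_1$,
\begin{equation}\label{delta}
\|g\|+\epsilon\leq C\delta.
\end{equation}
Thus, it suffices to show that $\delta=0$.

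By Lemma \ref{jacobi} and Fubini's theorem, $\int Zg=\int VZ\phi$. This is \eqref{key}, and it yields
\begin{equation}\label{small}
\Bigl|\int Z_0N\Bigr|\leq o(1)\,\delta.
\end{equation}
We will prove that $\int Z_0N\geq c\,\delta$.

\emph{Step 2: decomposition of $\R^n$.} We will choose first $\eta>0$ small, and then $\rho$ large depending on $\eta$. The terms $o(1)$ may depend on both, but the constants $c$ and $C$ depend on neither.

Let $\{x_i\}$ be a maximal $2\rho$-separated subset of $\{u>\eta\}$, with $x_0=0$. The balls $D_i=B_\rho(x_i)$ are disjoint, and we call $E$ the complement of their union. We apply Lemma \ref{compact} to arbitrary sequences of translates $u(x_i+\cdot)$. This gives $z_i$ and $\lambda_i$, with $1\leq\lambda_i\leq C_\eta$ and $|z_i-x_i|\leq C_\eta$, such that
\begin{equation}\label{bubbles}
\sup_i\ \sup_{B_{2\rho}(x_i)}\bigl|u-\Phi^{z_i,\lambda_i}\bigr|=o(1).
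\end{equation}
For $\rho$ large, $\Phi^{z_i,\lambda_i}\leq\eta/2$ outside $D_i$. By maximality and by \eqref{U}, we then have
\[u\leq\eta\quad\textrm{and}\quad U\leq\eta\qquad\textrm{in }E.\]
Moreover, $\inf_{i\neq0}|x_i|\to\infty$, because $u\to\Phi_\infty$ locally uniformly.

\emph{Step 3: the set $E$.} The function $\Psi(t)=t^p-t^{p_*}$ satisfies $|\Psi'|\leq C\eta^{p-1}$ in $[0,\eta]$, and $\Psi(t)\leq\epsilon\,t^p\log(1/t)$. Also, $N_1\leq C\eta^{p_*-1}|\phi|$ in $E$. Hence, for some $\vartheta>0$ depending only on $n$ and $\sigma$,
\[N\leq C\eta^\vartheta\bigl(|\phi|+\epsilon U\bigr)\qquad\textrm{in }E.\]
Let $\ell$ be as in Proposition \ref{sign}(i). By \eqref{dual} and \eqref{delta},
\[\int\ell\,\bigl(|\phi|+\epsilon U\bigr)\leq[\ell]\,\bigl(\|g\|+\epsilon\|U^{p_*}\|\bigr)\leq C\delta.\]
Therefore,
\begin{equation}\label{onE}
\int_EZ_0N\geq c_0\int_EWN-C\eta^\vartheta\delta.
\end{equation}

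\emph{Step 4: the central bubble.} In $D_0$ we have $N_1\leq o(1)|\phi|$. Also, $\int_{D_0}|\phi|\leq C\rho^n\delta$, by \eqref{dual} and \eqref{delta}. Thus $\int_{D_0}N_1\leq o(1)\delta$. On the other hand,
\[N_2=\epsilon\bigl(F_\infty\log(1/\Phi_\infty)+o(1)\bigr)\qquad\textrm{uniformly in }D_0.\]
Let $q=p_{*,\infty}+1$. The integral of $(\Phi_\infty^{0,\lambda})^q$ does not depend on $\lambda$, and so
\[\int_{\R^n}\dot\Phi_\infty F_\infty\log\frac1{\Phi_\infty}=\frac1q\,\frac{d}{d\lambda}\Big|_{\lambda=1}\int_{\R^n}(\Phi_\infty^{0,\lambda})^q\log\frac1{\Phi_\infty^{0,\lambda}}=\frac{\beta_\infty}q\int_{\R^n}\Phi_\infty^q>0.\]
Recall that $Z_0\to\dot\Phi_\infty$ locally uniformly. For $\rho$ large we deduce that $\int_{D_0}Z_0N\geq c\epsilon-o(1)\delta$, while $\int_{D_0}WN\leq C\epsilon+o(1)\delta$. Hence,
\begin{equation}\label{onD0}
\int_{D_0}Z_0N\geq c\int_{D_0}WN-o(1)\delta.
\end{equation}

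\emph{Step 5: the other bubbles.} Let $i\neq0$, and $F^{(i)}=F_{\lambda_i}(\cdot-z_i)$. We have $U=o(1)$ in $D_i$. By \eqref{bubbles}, $N=(1+o(1))F^{(i)}$ in $D_i$, uniformly in $i$. Moreover, by Lemma \ref{weights}(i),
\[\int_{\R^n\setminus D_i}WF^{(i)}\leq C_\eta\,\rho^{-2s}\,W*\gamma_1(z_i)\leq C_\eta\,\rho^{-2s}\int_{\R^n}WF^{(i)}.\]
Since $\lambda_i\geq1$ and $|z_i|\geq2$, Proposition \ref{sign}(ii) applies. Using also that $|Z_0|\leq CW$, we get for $\rho$ large
\begin{equation}\label{onDi}
\int_{D_i}Z_0N\geq\bigl(c_0-C_\eta\rho^{-2s}-o(1)\bigr)\int_{\R^n}WF^{(i)}\geq\frac{c_0}2\int_{D_i}WN.
\end{equation}

\emph{Step 6: conclusion.} Adding \eqref{onE}, \eqref{onD0}, and \eqref{onDi}, we find
\[\int Z_0N\geq\bigl(c-C\eta^\vartheta-o(1)\bigr)\delta.\]
We choose $\eta$ with $C\eta^\vartheta\leq c/2$. Then \eqref{small} forces $\delta=0$ for $j$ large. By \eqref{delta}, $p=p_*$ and $u=U$.
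\end{proof}

\begin{proof}[Proof of Theorem \ref{near}]
Arguing by contradiction, Lemma \ref{minimizer} and Proposition \ref{isolation} give the following for $\varepsilon$ small. There is no nontrivial bounded solution if $p<p_*$, and the only ones for $p=p_*$ are the functions $U^{z,\lambda}$. Part (a) now follows from Proposition \ref{bounded}.

In part (b), $U$ is comparable to $K*\chi_{B_1}$ by \eqref{U} and Lemma \ref{weights}(ii). Finally, $U(-x)$ is a solution with the same maximum as $U$, so it is a translate of $U$. Hence $U$ is even after a translation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Both conclusions are invariant under linear changes of variables. We use this to put $\mu$ in the position of Lewis \cite{Le}.

By \eqref{nondeg}, the function $P\mapsto\int|P\theta|^{2s}d\mu(\theta)$ attains its minimum among matrices with $\det P=1$. At a minimum point, the matrix $\int|P\theta|^{2s-2}P\theta\otimes P\theta\,d\mu$ is a multiple of the identity. In the variables $Px$, the new spectral measure is the image of $|P\theta|^{2s}\mu$ under $\theta\mapsto P\theta/|P\theta|$. Thus, after multiplying $L$ by a constant, we may assume that
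\[\A(\xi)=\int_{S^{n-1}}|\xi\cdot\theta|^{2s}d\nu(\theta),\qquad\int_{S^{n-1}}\theta\otimes\theta\,d\nu={\rm Id}.\]
In particular, $\nu$ has mass $n$. Since $t\leq t^s\leq t+1-s$ for $t\in[0,1]$, we obtain
\[1\leq\A\leq1+n(1-s)\qquad\textrm{on }S^{n-1}.\]
The result follows from Theorem \ref{near}, with $\sigma=1$.
\end{proof}

\section{Application to the Dirichlet problem}\label{sec7}

Here we prove Theorem \ref{apriori}, under its hypotheses. Let $u$ be a bounded nonnegative weak solution of \eqref{dir}, let $d(x)={\rm dist}(x,\R^n\setminus\Omega)$, and $\alpha=1/(p-1)$. Constants do not depend on $u$ unless we say so.

We recall the two results we need from \cite{RSV}, namely Theorem 1.5 and Proposition 1.7 there.

\begin{thm}[\cite{RSV}]\label{poh}
Let $w\in H^s(\R^n)$ solve $Lw=g$ in $\Omega$, with $w=0$ outside $\Omega$. Assume that $g$ is bounded and $|\nabla g|\leq Cd^{-s-1}$. Then $w/d^s$ is H\"older continuous in $\overline\Omega$, and $[w]_{C^{s+\kappa}(\{d>\rho\})}\leq C\rho^{-\kappa}$ for $0\leq\kappa<1+s$. Moreover, for all $e\in\R^n$,
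\[\int_\Omega\partial_ew\,Lw\,dx=-c\int_{\partial\Omega}\A(\nu)\Bigl(\frac w{d^s}\Bigr)^2(\nu\cdot e)\,d\mathcal H^{n-1},\]
where $\nu$ is the outer normal and $c>0$ depends only on $s$.
\end{thm}

By \cite[Theorem 1.1]{RSV}, this applies to $w=u$. We start with an interior bound, obtained by the method of \cite{PQS}, and a quantitative Hopf lemma.

\begin{lem}\label{interior}
We have $u\leq Cd^{-2s\alpha}$ in $\Omega$. Moreover, let $x\in\Omega$, and let $\bar x$ be a closest point on $\partial\Omega$. If $u(x)\geq\eta\,d(x)^{-2s\alpha}$, then $(u/d^s)(\bar x)\geq c_\eta\,d(x)^{-2s\alpha-s}$.
\end{lem}

\begin{proof}
For $R\leq d(x)$, the function $v=R^{2s\alpha}u(x+R\,\cdot)$ satisfies $Lv\geq\frac12v^p-C$ in $B_1$. We test with the function $\varphi$ of Lemma \ref{rep}, supported in $B_{1/4}$. Outside this ball, $L\varphi\leq-c|y|^{-n-2s}$. Doing the same with a second center at distance $1/2$, we get
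\begin{equation}\label{tail}
\int_{\R^n}\frac{v(y)}{(1+|y|)^{n+2s}}\,dy\leq C.
\end{equation}
Consequently, wherever $v$ is bounded it has a uniform interior H\"older bound. This follows by truncating $v$ and applying the interior estimates of \cite{RS}.

Assume that the first claim fails. The doubling lemma of \cite{PQS} gives rescaled solutions $v_j$ with $v_j(0)=1$ and $v_j\leq C$ in $B_j$, and whose nonlinearities converge to $t^p$. By \eqref{tail} at larger scales, $\int_{|y|>R}v_j|y|^{-n-2s}\leq CR^{-2s}$ for $1\leq R\leq j$. Thus, a subsequence converges to a nontrivial bounded solution of \eqref{eq}, a contradiction.

For the second claim, take $R=d(x)$. By the H\"older bound, $v\geq\eta/2$ in a ball $B_r$, with $r=r(\eta)\leq1/4$. Let $D=B_{1/4}(y_0)$ be the ball tangent to $\partial B_1$ from inside at the image of $\bar x$, and let $w=(\frac1{16}-|y-y_0|^2)_+^s$. Then $Lw$ is constant in $D$, as one sees by restricting to lines.

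Let $\psi\in C_c^\infty(B_r)$ be a cutoff function. Since $a\geq\Lambda^{-1}$, we have $L(\frac\eta2\psi+c_\eta w)\leq0$ in $D$ for $c_\eta$ small. By comparison, $v\geq c_\eta w$ in $D$, and the claim follows.
\end{proof}

Let $\mathcal E=\int_\Omega u^{p+1}$. Testing \eqref{dir} with $u$, and using that $\int_{\R^n\setminus\Omega}|x-y|^{-n-2s}dy\geq c\,d(x)^{-2s}$, we find
\begin{equation}\label{hardy}
\int_\Omega\frac{u^2}{d^{2s}}\leq C\|u\|^2_{H^s(\R^n)}\leq C(\mathcal E+1).
\end{equation}

\begin{lem}\label{rellich}
We have $\int_{\partial\Omega}(u/d^s)^2\leq C(\mathcal E+1)$.
\end{lem}

\begin{proof}
By a finite covering, it suffices to bound $\int_{\partial\Omega}(\psi u/d^s)^2$, where $\psi\in C_c^\infty$ and $\nu\cdot e\geq\frac12$ on $\partial\Omega\cap{\rm supp}\,\psi$ for some unit vector $e$. The function $w=\psi u$ satisfies $Lw=\psi f(u)+[L,\psi]u$ in $\Omega$. Here $[L,\psi]u=uL\psi-I(u,\psi)$, where $I(u,\psi)$ is the integral of the product of the increments of $u$ and $\psi$ against the L\'evy measure.

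We first check that Theorem \ref{poh} applies to $w$. In this paragraph, constants may depend on $u$. The function $I(u,\psi)$ is bounded and continuous, because $u\in C^s(\R^n)$. Its gradient is $I(\nabla u,\psi)+I(u,\nabla\psi)$. The second term is bounded, and
\[|I(\nabla u,\psi)(x)|\leq C\int_{\R^n}|\nabla u(x)-\nabla u(x+y)|\,\frac{\min\{|y|,1\}}{|y|^{n+2s}}\,dy\leq Cd(x)^{-s-1}.\]
For $|y|<d(x)/2$, we used the interior bound of Theorem \ref{poh} with $1+s>\kappa>\max\{s,1-s\}$. For the remaining $y$, we used that $|\nabla u|\leq Cd^{s-1}$ and summed over dyadic annuli.

It remains to bound $\int_\Omega\partial_ew\,Lw$. Integrating by parts,
\[\Bigl|\int_\Omega\partial_ew\,\psi f(u)\Bigr|=\Bigl|\int_\Omega\psi\,\partial_e\psi\Bigl(uf(u)-2\int_0^uf\Bigr)\Bigr|\leq C(\mathcal E+1).\]
Next, since $a$ is bounded, we have $|\nabla\A(\xi)|\leq C|\xi|^{2s-1}$. Hence,
\[|\A(\xi)-\A(\xi')|\leq C(1+|\xi-\xi'|)^2(1+|\xi|)^{2s-1}.\]
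As $\hat\psi$ decays rapidly, Young's inequality shows that $[L,\psi]$ maps $H^s$ boundedly into $H^{1-s}$. Therefore,
\[\Bigl|\int\partial_ew\,[L,\psi]u\Bigr|\leq C\|w\|_{H^s}\|u\|_{H^s}\leq C(\mathcal E+1),\]
and the lemma follows from Theorem \ref{poh}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{apriori}]
For $\eta$ and $\delta$ small, let $S=\{0<d<\delta,\ u>\eta\,d^{-2s\alpha}\}$. In $\{d\geq\delta\}$ we have $u\leq C_\delta$. In $\{0<d<\delta\}\setminus S$ we have $u^{p+1}\leq\eta^{p-1}u^2d^{-2s}$. For $x\in S$, Lemma \ref{interior} gives
\[u(x)^{p+1}\leq Cd(x)^{-4s\alpha-2s}\leq C_\eta\,(u/d^s)^2(\bar x).\]
We integrate this last inequality along the normals to $\partial\Omega$. Using \eqref{hardy} and Lemma \ref{rellich}, we obtain
\[\mathcal E\leq C_\delta+\bigl(C\eta^{p-1}+C_\eta\delta\bigr)(\mathcal E+1).\]
Choosing first $\eta$ and then $\delta$, we deduce that $\mathcal E\leq C$.

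Finally, since $p<p_*$, there is $m$ with $\max\{\frac n{2s},\frac{p+1}p\}<m<\frac{p+1}{p-1}$. The linear estimate $\|u\|_{L^\infty}\leq C\|f(u)\|_{L^m}$, see \cite[Proposition 8.5]{RSV}, yields
\[\|u\|_{L^\infty}\leq C+C\,\mathcal E^{1/m}\,\|u\|_{L^\infty}^{p-\frac{p+1}m}.\]
The last exponent is less than one, and the proof is complete.
\end{proof}

\end{document}
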